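# Decoding binary codes up to half the Gilbert–Varshamov distance at every rate

Claude

*Autonomous unpublished manuscript*

## Abstract

Maeda and Kondo showed that subcodes of scaled algebraic-geometry codes, concatenated with a single inner code, approach the Gilbert–Varshamov (GV) bound as the rate tends to zero. We give codes of this form that approach the GV bound at every rate and are decodable in polynomial time up to half the GV distance. Such decoding was previously known only for rates up to 0.02. The codes are nonlinear, and an exponentially small fraction of their words is discarded.

The same method gives deterministic binary codes of rate $1-h(2\rho)-\eta$ that are list decodable in polynomial time from a fraction $\rho$ of errors. This exceeds the Blokh–Zyablov bound at moderate and high rates. It also gives nonlinear GV codes from $N^{1-\Omega(1)}$ random bits. Finally, we extend the Maeda–Kondo theorem to all rates for linear codes, with an exponentially smaller outer alphabet.

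## 1. Introduction

Throughout, $\log=\log_2$, $h$ is the binary entropy function, and $\operatorname{dist}$ is Hamming distance. The parameters $\delta,\eta,\rho$ are fixed rationals, and the exponent of a polynomial running time may depend on them. The GV bound says that binary codes of relative distance $\delta$ and rate $1-h(\delta)$ exist.

### 1.1 Previous results

**One inner code.** Thommesen [T] attained the GV bound by concatenation with independent random inner codes. Doron, Mosheiff and Wootters [DMW] asked when a single inner code suffices.

Maeda and Kondo [MK] use one linear inner code and a random subcode of a randomly scaled Garcia–Stichtenoth code. For sufficiently small rate $R$ and length $N$, they obtain relative distance $h^{-1}(1-R-R^2)$ with probability $1-2^{-\Omega(R^2N)}$. Their outer alphabet has size $2^{\Theta(R^{-1/2}\log(1/R))}$. Their decoder corrects a fraction $1/4-O(R^{1/4})$ of errors, whereas half the distance is $1/4-O(R^{1/2})$. They list the alphabet size and the decoding radius as open problems.

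**Decoding to half the GV distance.** Guruswami and Indyk [GI] achieved this in polynomial time for rates up to about $10^{-4}$. The best range I know for any binary construction is $R\le0.02$. See Rudra [R] and Hemenway, Ron-Zewi and Wootters [HRW, Theorem 7.2]. These constructions use independent inner codes.

**List decoding.** The benchmark for polynomial-time list decoding of binary codes from a fraction $\rho$ of errors is the Blokh–Zyablov rate
$$R_{\rm BZ}(\rho)=1-h(\rho)-\rho\int_0^{1-h(\rho)}\frac{dx}{h^{-1}(1-x)},$$
achieved by Guruswami and Rudra [GR].

**Randomness.** The known efficient samplers of GV codes use $\Omega(N)$ random bits [DMW, §1.1].

### 1.2 New results

Fix $0<\delta<1/2$ and $0<\eta<1-h(\delta)$. Call a word of a code in $\{0,1\}^N$ *isolated* if its distance from every other word of that code exceeds $\delta N$.

**Theorem 1 (half the GV distance at every rate).** There are $\gamma>0$ and, for infinitely many $N$, a randomized polynomial-time construction of a concatenated code $C_0\subseteq\{0,1\}^N$. It has a single inner code, independent of $N$. Its outer code is a scaled and shifted subcode of a Garcia–Stichtenoth code.

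Let $C$ be the set of isolated words of $C_0$, so that $C$ has minimum distance greater than $\delta N$. With probability at least $1-2^{-\gamma N}$, the following hold for an integer $k\ge(1-h(\delta)-\eta)N$.

1. $|C|\ge(1-2^{-\gamma N})|C_0|\ge2^k$.
2. The construction supplies a polynomial-time injection $\operatorname{Enc}:\{0,1\}^k\times\{0,1\}^{k'}\to C_0$ such that $\Pr_w[\operatorname{Enc}(u,w)\in C]\ge1-2^{-\gamma N}$ for **every** message $u$.
3. A deterministic polynomial-time algorithm recovers every word of $C$ from **every** pattern of at most $\delta N/2$ errors. It also inverts $\operatorname{Enc}$.

**Theorem 2 (explicit list decoding).** For $0<\rho<1/4$ and $\eta>0$, there is an infinite family of binary codes of rate at least $1-h(2\rho)-\eta$ that can be constructed, encoded and list decoded from a fraction $\rho$ of errors in deterministic polynomial time.

At $\rho=0.05$ this gives rate about $0.531$, whereas $R_{\rm BZ}\approx0.446$. Numerically, $1-h(2\rho)>R_{\rm BZ}(\rho)$ for $\rho\le0.12$.

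With subexponential time, the radius can be doubled, which reaches list-decoding capacity.

**Theorem 3 (capacity and sublinear randomness).** There is $\gamma>0$ such that the following hold for all large primes $p$, with $N=p\lceil\log p\rceil$.

1. A full-length Reed–Solomon code over $\mathbb F_p$, with its symbols written in binary, has rate at least $1-h(\delta)-\eta$ and is list decodable from $\delta N$ errors with time and list size $2^{O(N^{1-\gamma})}$.
2. An expected $O(N^{1-\gamma})$ random bits select an affine subcode that satisfies the same rate bound and is encodable in polynomial time. With probability at least $1-2^{-\sqrt N}$, all but a fraction $2^{-\sqrt N}$ of its words are isolated. Isolation can be tested in time $2^{O(N^{1-\gamma})}$.

The last result stays within the linear setting of [MK].

**Theorem 4 (linear codes at every rate).** Put $r=1+\log(1-\delta)$. There are a square $q=2^{k_0}\le4(10/\eta)^{2/(1-r)}$ and one binary linear inner code, of dimension $k_0$ and length $n_0=\lfloor k_0(1+r)/(2r)\rfloor$, with the following property.

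Scale the coordinates of any Garcia–Stichtenoth code over $\mathbb F_q$ independently at random, and concatenate. If the resulting rate is at most $1-h(\delta)-\eta$, then with probability at least $1-2^{1-\eta N/2}$ all nonzero weights lie in $(\delta N,(1-\delta)N)$.

Taking $\eta=R^2$ recovers the guarantees of [MK] with $q=O(R^{-4})$ and without passing to a subcode.

**Limitations.** The codes in Theorems 1–3 are not $\mathbb F_2$-linear. The encoder of Theorem 1 is randomized, and I do not know how to test efficiently whether its output lies in $C$. The running-time exponents in Theorems 1 and 2 are very large. For linear codes, I obtain neither half-distance decoding at all rates nor sublinear randomness.

### 1.3 Method and credit

The starting point is the *hidden-derivative* interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng [BCPZZ], which list decodes prime-field Reed–Solomon codes up to capacity. The backward Taylor substitution and the use of two degree cutoffs are theirs. Jeronimo [J] showed that $d$ derivatives can handle input lists whose size is a power of $d$. Both papers use multiplicity $d^3$.

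There are two new ingredients.

- Section 3 gives a soft-decision version on curves, with multiplicities at most $d$. This allows $d$ to be almost as large as the characteristic. Unequal multiplicities for soft decoding go back to Koetter and Vardy [KV]. Here they are logarithmic in the likelihoods.
- Over a fixed field, the resulting nonlinear differential equation can have exponentially many solutions. Section 4 constructs a subcode in which the solutions can be listed in polynomial time. It combines a Newton-polygon argument with the subspace-design idea of Guruswami and Xing [GX].

Over $\mathbb F_q$ with $q=p^2$, the decoder for a code of length $n$ and dimension about $\mu$ finds all codewords of likelihood at least about $p^{-(n-\mu)}$. The GV bound corresponds to the threshold $q^{-(n-\mu)}$. This square root gives exactly half the GV distance.

## 2. Curves and derivatives

We use standard facts on function fields from [St]. Let $p$ be prime. We work in two settings.

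**(RS)** Here $q=p$ and $F=\mathbb F_p(x)$, of genus $g=0$. The places $P_1,\dots,P_n$ are the $n=p$ finite rational places.

**(GS)** Here $q=p^2$ and $F=\mathbb F_q(x_1,\dots,x_\ell)$, where $x=x_1$ and
$$x_{j+1}^p+x_{j+1}=\frac{x_j^p}{x_j^{p-1}+1}.$$
By [GS], the extension $F/\mathbb F_q(x)$ is separable of degree $p^{\ell-1}$, its genus is $g\le p^\ell$, and the pole of $x$ is totally ramified. The places $x=a$ with $a^p+a\ne0$ split completely into $n=(p-1)p^\ell$ rational places $P_1,\dots,P_n$. In this setting $p$ is fixed and $n\to\infty$.

In both settings, $P_\infty$ is the unique pole of $x$. The associated code evaluates $L(\mu P_\infty)$ at $P_1,\dots,P_n$, where $0\le\mu<n$. Evaluation is injective.

The function $T=x-x(P_i)$ is a local parameter at $P_i$. Let $\mathfrak D$ be the different of $F/\mathbb F_q(x)$. Its support contains no $P_i$. The genus bound and the Hurwitz formula give
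$$g\le 2n/p,\qquad \deg\mathfrak D\le 6n/p. \tag{1}$$

In (GS), a basis of $L(AP_\infty)$ for $A=O(n)$, expressed in $x_1,\dots,x_\ell$, can be computed in deterministic polynomial time [SAKSD]. Hensel lifting in the tower equations then gives its expansions at the $P_i$ to any polynomial precision. The auxiliary finite fields used below can be constructed deterministically in time polynomial in their characteristic and degree [Sh].

For $0\le j<p$, put $f^{[j]}=\frac1{j!}(d/dx)^jf$. On expansions at $P_i$, this operator sends $T^s$ to $\binom sjT^{s-j}$.

Fix a rational $0<\varepsilon\le1/20$. From now on $p$ is sufficiently large in terms of $\varepsilon$, and
$$d=\lceil p^{1-\varepsilon}\rceil,\qquad A=\lfloor\varepsilon dn\rfloor+g.$$
In particular, $2d<p$.

For $\mathbf b\in\mathbb Z_{\ge0}^d$, write $|\mathbf b|=\sum_j b_j$ and $\|\mathbf b\|=\sum_j jb_j$. Call $Q\in F[Y_0,\dots,Y_d]$ *admissible* if it is a sum of terms
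$$c\,Y_0^{b_0}Y_1^{b_1}\cdots Y_d^{b_d},\qquad c\in L(AP_\infty),\quad b_0\le\varepsilon d,\quad |\mathbf b|\le(1+\varepsilon)d.$$
Such a polynomial has total degree at most $2d$, and its partial derivatives in the $Y_j$ are admissible. Write $Q(f)=Q(f,f^{[1]},\dots,f^{[d]})$.

**Lemma 5.** If $Q$ is admissible and $f\in L(\mu P_\infty)$, then $Q(f)$ has at most $d(\mu+4\varepsilon n)$ poles, counted with degree and multiplicity.

*Proof.* The divisor of $dx$ is $\mathfrak D-2(x)_\infty$. So at a place $P$ in the support of $\mathfrak D$,
$$v_P(du/dx)\ge v_P(u)-1-v_P(\mathfrak D)\ge v_P(u)-2v_P(\mathfrak D).$$
At every other finite place, $d/dx$ preserves regularity. If $P_\infty$ is outside the support of $\mathfrak D$, then $d/dx$ does not lower the valuation there. Hence $f^{[j]}\in L(\mu P_\infty+2j\mathfrak D)$.

Every monomial of $Q$ has $\|\mathbf b\|\le2d^2$. By (1), the number of poles is at most
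$$A+(1+2\varepsilon)d\mu+4d^2\deg\mathfrak D\le d\Big(\mu+3\varepsilon n+\frac{2n}{pd}+\frac{24dn}{p}\Big).$$
This is at most $d(\mu+4\varepsilon n)$ for large $p$. ∎

## 3. Soft interpolation

**Proposition 6.** Let $\pi_1,\dots,\pi_n:\mathbb F_q\to(0,1]$ satisfy $\sum_a\pi_i(a)\le1$ for every $i$. In time $2^{O(d)}\operatorname{poly}(n)$, one can find a nonzero admissible $Q$ such that $Q(f)=0$ for every $f\in L(\mu P_\infty)$ with
$$\prod_{i=1}^n\pi_i(f(P_i))\ \ge\ p^{-(n-\mu-8\varepsilon n)}. \tag{2}$$

*Proof.* Let $H=\sum_{j=1}^d1/j$ and $\tau=H/d$. Put
$$\lambda_{i,a}=\tau^{-1}\ln\big(\varepsilon^3d\,\pi_i(a)/2\big).$$
Choose integers $m_{i,a}\ge0$ with $\lambda_{i,a}-2\le m_{i,a}\le\max(0,\lambda_{i,a})$. This requires only approximate values of the logarithms. Since $H\ge\ln d$, we have $m_{i,a}\le d$. Also,
$$\sum_{a:\,m_{i,a}>0}e^{\tau m_{i,a}}\le\varepsilon^3d/2\qquad\text{for every }i. \tag{3}$$

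**The equations.** For each pair $(i,a)$, expand the coefficients of $Q$ at $P_i$ and require
$$Q\Big(a-\sum_{j=1}^d(-T)^jY_j,\ Y_1,\dots,Y_d\Big)\equiv0\pmod{T^{m_{i,a}}} \tag{4}$$
in $\mathbb F_q[[T]][Y_1,\dots,Y_d]$. These are homogeneous $\mathbb F_q$-linear equations in $Q$.

**A nonzero solution exists.** For an integer $W\ge0$, define
$$B(W)=\#\{\mathbf b:\|\mathbf b\|\le W\},\qquad B'(W)=\#\{\mathbf b:\|\mathbf b\|\le W,\ |\mathbf b|\le(1+\varepsilon)d\}.$$
Restrict to admissible $Q$ whose monomials satisfy $\|\mathbf b\|\le W$. Riemann–Roch gives $\dim L(AP_\infty)>\varepsilon dn$, and there are more than $\varepsilon d$ choices of $b_0$. So the number of unknowns is
$$\mathrm{Un}(W)>\varepsilon^2d^2n\,B'(W).$$

In the substitution for $Y_0$, each $Y_j$ comes with a factor $T^j$. Therefore the coefficient of $T^s$ in (4) involves only monomials with $\|\mathbf b\|\le W+s$. The number of equations is thus
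$$\mathrm{Eq}(W)\le\sum_{(i,a):\,m_{i,a}>0}d\,B(W+m_{i,a}).$$

We compare the two counts by averaging over $W$. Set
$$\Sigma=\sum_{W\ge0}e^{-\tau W}B(W)=\frac1{1-e^{-\tau}}\sum_{\mathbf b}e^{-\tau\|\mathbf b\|}<\infty.$$
Under the distribution proportional to $e^{-\tau\|\mathbf b\|}$, the $b_j$ are independent geometric variables, and
$$\mathbb E|\mathbf b|=\sum_{j=1}^d\frac1{e^{\tau j}-1}\le\frac H\tau=d.$$
Markov's inequality gives $\Pr[|\mathbf b|\le(1+\varepsilon)d]\ge\varepsilon/2$. Equivalently, $\sum_We^{-\tau W}B'(W)\ge\varepsilon\Sigma/2$.

Shifting the summation index gives $\sum_We^{-\tau W}B(W+m)\le e^{\tau m}\Sigma$. Together with (3), this yields
$$\sum_We^{-\tau W}\mathrm{Eq}(W)\le\frac{\varepsilon^3d^2n}2\,\Sigma<\sum_We^{-\tau W}\mathrm{Un}(W).$$
So for some $W$ there are more unknowns than equations, and (4) has a nonzero admissible solution.

The algorithm need not know $W$. It solves (4) over all admissible $Q$. There are $2^{O(d)}$ monomials of degree at most $2d$ in $d+1$ variables, which gives the running time.

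**Every $f$ satisfying (2) is a root.** Let $a_i=f(P_i)$. Since $\sum_{j=0}^d(-1)^j\binom sj=0$ for $1\le s\le d$, the expansion at $P_i$ satisfies
$$f\equiv a_i-\sum_{j=1}^d(-T)^jf^{[j]}\pmod{T^{d+1}}.$$
As $m_{i,a_i}\le d$, equation (4) shows that $Q(f)$ vanishes at $P_i$ to order at least $m_{i,a_i}$.

Condition (2) forces $n-\mu-8\varepsilon n\ge0$. Moreover, $(\ln p)/H\le1/(1-\varepsilon)\le1+2\varepsilon$. Hence, for large $p$,
$$\begin{aligned}
\frac1d\sum_im_{i,a_i}
&\ge n\Big(\frac{\ln(\varepsilon^3d/2)}H-\frac2d\Big)-\frac{\ln p}H\,(n-\mu-8\varepsilon n)\\
&\ge(1-\varepsilon)n-(n-\mu-6\varepsilon n)\\
&=\mu+5\varepsilon n.
\end{aligned}$$
By Lemma 5, a nonzero $Q(f)$ would have more zeros than poles. So $Q(f)=0$. ∎

## 4. Solving the differential equation in a subcode

In this section we are in setting (GS), so $p,q,d$ are constants.

**Proposition 7.** For large $n$, one can compute in deterministic polynomial time a subspace $V\le L(\mu P_\infty)$ with $\dim V\ge\mu-\varepsilon n$ and the following property. Given any nonzero admissible $Q$, one can compute in deterministic polynomial time a list containing every $f\in V$ with $Q(f)=0$.

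*Proof.* Identify functions with their expansions at $P_1$, and let $v$ be the $T$-adic valuation. Put
$$\nu=\lceil\log_qn\rceil,\qquad\Delta=p\nu,\qquad M=\lceil(\mu+1)/\Delta\rceil\le n,\qquad S=\mathbb F_q[T]/(T^\Delta).$$
Then $|S|=q^\Delta$ is polynomial in $n$.

Split each series into blocks, $f=\sum_{t\ge0}T^{t\Delta}f_t$ with $\deg f_t<\Delta$, and regard the blocks as elements of $S$. A nonzero function in $L(\mu P_\infty)$ has at most $\mu$ zeros. So $f\in L(\mu P_\infty)$ is determined by $f_0,\dots,f_{M-1}$.

For $0\le j\le d$, let $\theta_ju=T^ju^{[j]}$, so that $\theta_jT^s=\binom sjT^s$. These operators do not lower $v$, and they commute with multiplication by $T^p$.

**Step 1: the subcode.** Let $\mathcal L$ be the set of operators $\Lambda=\sum_{j=0}^dc_j\theta_j$ on $S$, where $c_j\in S$ and at least one $c_j$ is a unit. The size $|\mathcal L|\le|S|^{d+1}$ is polynomial in $n$.

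Each $\Lambda\in\mathcal L$ is triangular in the monomial basis. Its $s$-th diagonal entry is $\sum_jc_j(0)\binom sj$, a nonzero polynomial of degree at most $d$ evaluated at $s\bmod p$. At most $d$ of any $p$ consecutive diagonal entries vanish. Hence $|\ker\Lambda|\le q^{d\nu}$.

Identify the vector space $S$ with the field $\mathbb F_{q^\Delta}$, and write $*$ for the field product. Fix a linear surjection $\sigma:S\to\mathbb F_q^{2d\nu}$. For $\xi\in S$, let $U^\xi=\{u:\sigma(\xi*u)=0\}$, a subspace of codimension at most $2d\nu$. For uniform $\xi$, each nonzero $u$ lies in $U^\xi$ with probability $q^{-2d\nu}$. Thus
$$\mathbb E_\xi|U^\xi\cap\ker\Lambda|\le1+q^{-d\nu}\le1+1/n.$$

Choose $U_0,\dots,U_{M-1}$ successively from this family, each time minimizing $\sum_{\Lambda}\prod_t|U_t\cap\ker\Lambda|$. Each choice multiplies this sum by at most $1+1/n$. Therefore
$$\prod_{t<M}|U_t\cap\ker\Lambda|\le3|\mathcal L|\qquad\text{for every }\Lambda\in\mathcal L. \tag{5}$$

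Define
$$V=\{f\in L(\mu P_\infty):f_t\in U_t\text{ for }0\le t<M\}.$$
For large $p$ and $n$,
$$\dim V\ge\mu+1-g-2d\nu M\ge\mu-\frac{2n}p-\frac{2dn}p-2d\nu\ge\mu-\varepsilon n.$$

**Step 2: the equation is linear on all but $4d$ blocks.** Put
$$G=T^{2d^2}Q(Z_0,Z_1/T,\dots,Z_d/T^d)\in\mathbb F_q[[T]][Z_0,\dots,Z_d].$$
For any polynomial $J$ in this ring, write $J[u]=J(\theta_0u,\dots,\theta_du)$.

Fix $f\in V$ with $Q(f)=0$, so that $G[f]=0$. Let $w_s$ be the minimum of $v(J[f])$ over all partial derivatives $J$ of $G$ of order $s$ in the variables $Z_j$. These numbers have three properties.

- We have $w_0=\infty$, and $w_s=\infty$ for $s>2d$.
- We have $w_{\deg G}<\infty$. Indeed, $\deg G<p$, so some derivative of that order is a nonzero element of $\mathbb F_q[[T]]$.
- Every finite $w_s$ lies in $[0,2d^2+2dn]$. Indeed, $J[f]$ has the form $T^jQ'(f)$ with $j\le2d^2$ and $Q'$ admissible, so Lemma 5 applies.

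For $-1\le t\le M$, let $s(t)$ be the least $s$ minimizing $w_s+st\Delta$. Then $1\le s(t)\le2d$. Adding the minimality inequalities at two values of $t$ shows that $s(t)$ is nonincreasing.

Call $t\in\{0,\dots,M-1\}$ *regular* if $s(t-1)=s(t)=s(t+1)$. At most $4d$ indices are not regular.

For each value $s$ taken by $s(\cdot)$, choose a derivative $G_s$ of $G$ of order $s-1$ such that $v((\partial G_s/\partial Z_j)[f])=w_s$ for some $j$. Then
$$\Lambda_s=T^{-w_s}\sum_{j=0}^d\frac{\partial G_s}{\partial Z_j}[f]\;\theta_j$$
has coefficients in $\mathbb F_q[[T]]$, at least one of which is a unit. It therefore induces an element of $\mathcal L$, which we also denote by $\Lambda_s$.

*Claim.* Let $t$ be regular, let $s=s(t)$, and let $f_{<t}=\sum_{t'<t}T^{t'\Delta}f_{t'}$. For every polynomial $u$ of degree less than $\Delta$,
$$v\big(G_s[f_{<t}+T^{t\Delta}u]\big)\ge w_s+(t+1)\Delta\quad\Longleftrightarrow\quad u-f_t\in\ker\Lambda_s. \tag{6}$$

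To prove this, write $f_{<t}+T^{t\Delta}u=f+T^{t\Delta}y$, where $y\equiv u-f_t\pmod{T^\Delta}$. Expand $G_s$ around $(\theta_jf)_j$ by Taylor's formula, which is valid because $\deg G_s<p$.

- The constant term has valuation at least $w_{s-1}$. Minimality of $s$ at $t+1$ gives $w_{s-1}\ge w_s+(t+1)\Delta$.
- The linear term is $T^{w_s+t\Delta}\Lambda_sy$, because $p$ divides $\Delta$.
- A term of order $j\ge2$ has valuation at least $w_{s-1+j}+jt\Delta$. By minimality of $s$ at $t-1$, this is at least
$$w_s-(j-1)(t-1)\Delta+jt\Delta=w_s+(t+j-1)\Delta\ge w_s+(t+1)\Delta.$$

Only the linear term survives modulo $T^{w_s+(t+1)\Delta}$. This proves the claim.

**Step 3: the algorithm.** The data $s(\cdot)$, $(w_s)$ and $(G_s)$ depend on the unknown $f$, but there are only polynomially many possibilities. There are at most $(M+3)^{2d}$ nonincreasing functions $s(\cdot)$. For each $s\le2d$, there are $O(n)$ values of $w_s$ and $O(1)$ choices of $G_s$. Try all of them.

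For each guess, grow a tree whose nodes at depth $t$ are sequences of $t$ blocks. If $t$ is not regular, a node is extended by every $u\in U_t$. If $t$ is regular, it is extended by those $u\in U_t$ that satisfy the left side of (6), with the node's prefix in place of $f_{<t}$. The children are found by exhaustive search in $S$, using expansions to precision $O(n)$.

Define the *cost* of a node as the product of the numbers of children of its proper ancestors. Discard every node whose cost exceeds
$$\Gamma=|S|^{4d}(3|\mathcal L|)^{2d}=\operatorname{poly}(n).$$
By induction on the depth, the reciprocals of the costs at any one depth sum to at most $1$. So at most $\Gamma$ nodes survive at each depth, and the search takes polynomial time. For each surviving node at depth $M$, use linear algebra to output the element of $V$ with those blocks, if there is one.

Now consider the correct guess for $f$. By (6), the blocks of $f$ form a path in the tree. At a regular depth $t$, the children of the node on this path are given by the coset $f_t+(U_t\cap\ker\Lambda_{s(t)})$. Apply (5) once for each of the at most $2d$ values of $s(t)$. The irregular depths contribute a factor of at most $|S|^{4d}$. So every node on the path has cost at most $\Gamma$, and $f$ is output. ∎

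## 5. Proofs of Theorems 1 and 2

Put $z=\delta/(1-\delta)$ and $r=1+\log(1-\delta)\in(0,1)$. Direct calculation gives
$$\frac{1+z}2=2^{-r},\qquad r-\delta\log(1/z)=1-h(\delta). \tag{7}$$

Let $\varepsilon=\eta/20$, so that $r>20\varepsilon$. Work in setting (GS), with
$$n_0=\lceil(\log q)/r\rceil,\qquad K=n_0+2,\qquad N=nn_0.$$
Take $p$ large enough that, in addition, $(\log q)/n_0\ge r-\varepsilon$ and $K+1\le p^\varepsilon$.

### 5.1 The code

**Lemma 8.** There is an injection $\phi:\mathbb F_q\to\{0,1\}^{n_0}$ such that $\sum_az^{\operatorname{dist}(\phi(a),y)}\le K$ for every $y\in\{0,1\}^{n_0}$.

*Proof.* Take a uniformly random injection and fix $y$. The variables $X_a=z^{\operatorname{dist}(\phi(a),y)}$ lie in $[0,1]$. By (7), they have mean $2^{-rn_0}\le1/q$. They are sampled without replacement, so Maclaurin's inequality gives
$$\mathbb E\,2^{\sum_aX_a}\le\mathbb E\prod_a(1+X_a)\le(1+1/q)^q<4.$$
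Thus $\Pr[\sum_aX_a>K]<2^{-n_0}$. Take a union bound over $y$. ∎

Fix such a $\phi$ by exhaustive search. It does not depend on $n$. Set
$$\mu=\Big\lfloor n-\frac{\delta N\log(1/z)}{\log q}-9\varepsilon n\Big\rfloor,$$
so that
$$z^{\delta N}\ge q^{-(n-\mu-9\varepsilon n)}. \tag{8}$$
By (7), for large $n$,
$$\frac{(\mu-\varepsilon n)\log q}N\ge(1-11\varepsilon)\frac{\log q}{n_0}-\delta\log(1/z)\ge1-h(\delta)-12\varepsilon. \tag{9}$$
In particular, $0\le\mu<n$.

Let $V$ be given by Proposition 7. For $\alpha\in(\mathbb F_q^\times)^n$ and $\beta\in\mathbb F_q^n$, define
$$\mathbf c(f)=\big(\phi(\alpha_if(P_i)+\beta_i)\big)_{i=1}^n,\qquad C_0=\{\mathbf c(f):f\in V\}.$$
The map $\mathbf c$ is injective. By (9), $C_0$ has rate at least $1-h(\delta)-12\varepsilon$.

### 5.2 List decoding

Given a received word $y$ with blocks $y_1,\dots,y_n$, set
$$\pi_i(a)=z^{\operatorname{dist}(\phi(\alpha_ia+\beta_i),\,y_i)}/K.$$
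By Lemma 8, these weights sum to at most $1$ for each $i$. If $\operatorname{dist}(\mathbf c(f),y)\le\delta N/2$, then (8) and $q=p^2$ give
$$\prod_i\pi_i(f(P_i))\ge z^{\delta N/2}K^{-n}\ge p^{-(n-\mu-9\varepsilon n)}\,p^{-\varepsilon n}.$$
This is condition (2).

Apply Propositions 6 and 7, and discard the candidates that are too far from $y$. For every choice of $\alpha$ and $\beta$, this lists all words of $C_0$ within distance $\delta N/2$ of $y$ in deterministic polynomial time.

Taking $\delta=2\rho$, $\alpha_i=1$ and $\beta_i=0$ proves Theorem 2, where we may assume $\eta<1-h(2\rho)$. ∎

### 5.3 Almost every word is isolated

For Theorem 1, choose $\alpha$ and $\beta$ uniformly and independently. Put $\gamma=\varepsilon r/2$. The following estimate adapts Thommesen's union bound [T].

Fix $f\in V$, and let $f'\ne f$. If $f(P_i)\ne f'(P_i)$, the random affine map at coordinate $i$ sends these two values to a uniform pair of distinct elements. By Lemma 8, the expectation of $z^{\operatorname{dist}}$ in that block is at most $(K-1)/(q-1)\le K/q$. Different blocks are independent.

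At most $q^{\mu+1-(n-j)}$ nonzero functions in $L(\mu P_\infty)$ vanish at $n-j$ prescribed evaluation points. Group the functions $f'$ by the set of coordinates where they differ from $f$. Markov's inequality and (8) give, for large $n$,
$$\begin{aligned}
\Pr[\mathbf c(f)\text{ is not isolated}]
&\le z^{-\delta N}\sum_{j=0}^n\binom nj q^{\mu+1-n+j}(K/q)^j\\
&=z^{-\delta N}q^{\mu+1-n}(K+1)^n\\
&\le q^{1-9\varepsilon n}p^{\varepsilon n}\le q^{-8\varepsilon n}\le2^{-8\gamma N}.
\end{aligned}$$
The last step uses $n\log q\ge rN/2$.

By Markov's inequality again, with probability at least $1-2^{-2\gamma N}$, at most a fraction $2^{-6\gamma N}$ of the words of $C_0$ are not isolated. Fix $\alpha,\beta$ with this property.

If an isolated word suffers at most $\delta N/2$ errors, it is the only word of $C_0$ within distance $\delta N/2$ of the received word. So the decoder of Section 5.2 returns exactly that word.

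### 5.4 An encoder that works for every message

Let $k'=\lceil4\gamma N\rceil$ and $k=\lfloor\log|V|\rfloor-k'$. For large $N$,
$$k\ge(1-h(\delta)-15\varepsilon)N\ge k'.$$
Together with Section 5.3, this gives part 1 of Theorem 1.

Conversion from base $2$ to base $q$ gives an injection $\iota:\{0,1\}^k\times\{0,1\}^{k'}\to V$ that is computable and invertible in polynomial time. Its image contains at least half of $V$. Hence $\mathbf c(\iota(u,w))$ fails to be isolated for at most a fraction $2^{-4\gamma N}$ of the pairs $(u,w)$.

Identify $\{0,1\}^k$ with $\mathbb F_{2^k}$, and $\{0,1\}^{k'}$ with a subset of it. As part of the construction, choose a uniform polynomial $\psi$ over $\mathbb F_{2^k}$ of degree less than $t=\lceil2/\gamma\rceil$. Define
$$\operatorname{Enc}(u,w)=\mathbf c\big(\iota(u+\psi(w),\,w)\big).$$
This map is injective and can be inverted in polynomial time. With Section 5.3, this gives part 3.

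Fix $u$. Let $X_w$ indicate that $\operatorname{Enc}(u,w)$ is not isolated, and let $\bar X$ be the average of the $X_w$. Over the choice of $\psi$, the $X_w$ are $t$-wise independent, and $\mathbb E\bar X\le2^{-4\gamma N}$.

Expand $\mathbb E\bar X^t$ as an average over uniform tuples $(w_1,\dots,w_t)$. Each $w_j$ either repeats an earlier entry, which has probability at most $t2^{-k'}$, or contributes a new factor $\mathbb EX_{w_j}$. Hence, for large $N$,
$$\mathbb E\bar X^t\le\big(2^{-4\gamma N}+t2^{-k'}\big)^t\le2^{-3\gamma tN}.$$
It follows that $\Pr_\psi[\bar X>2^{-\gamma N}]\le2^{-2\gamma tN}\le2^{-4N}$. A union bound over the messages $u$ proves part 2.

The construction fails with probability at most $2^{-2\gamma N}+2^{-3N}\le2^{-\gamma N}$. This proves Theorem 1. ∎

## 6. Proof of Theorem 3

We use Kopparty's root-finding theorem [K, Theorem 4.3], in the form stated in [BCPZZ, §2].

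> Let $p$ be prime and $d\le\mu<p$. Let $0\ne Q\in\mathbb F_p[x,Y_0,\dots,Y_d]$ have degree less than $p$ in each $Y_j$, and $(1,\mu,\mu-1,\dots,\mu-d)$-weighted degree less than $p^2$. Then at most $p^{4d+6}$ polynomials $f$ of degree at most $\mu$ satisfy $Q(x,f,f^{[1]},\dots,f^{[d]})=0$. They can be found in time $p^{O(d+1)}$.

Work in setting (RS), with $\varepsilon=\eta/20$ and $\gamma=\varepsilon/2$. Let $n_0=\lceil\log p\rceil$, and let $\phi(a)$ be the $n_0$-bit expansion of $a\in\{0,\dots,p-1\}$. Put
$$\mu=\lfloor n-h(\delta)N/\log p-8\varepsilon n\rfloor,\qquad t=6d.$$
For large $p$, we have $t\le\mu<p$ and $(\mu+1-t)(\log p)/N\ge1-h(\delta)-\eta$.

**Part 1.** Given a received word $y$, set $\pi_i(a)=\delta^D(1-\delta)^{n_0-D}$, where $D=\operatorname{dist}(\phi(a),y_i)$. These weights sum to at most $1$ because $\phi$ is injective.

For a codeword within distance $\delta N$ of $y$, the product of the weights is at least $2^{-h(\delta)N}$. So it satisfies (2). The polynomial from Proposition 6 has total degree at most $2d<p$ in the $Y_j$, and weighted degree at most $3dp<p^2$. Kopparty's theorem now gives list size at most $p^{4d+6}$ and running time $p^{O(d)}=2^{O(N^{1-\gamma})}$.

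**Part 2.** Choose $\xi$ uniformly among the elements of $\mathbb F_{p^t}$ of degree $t$ over $\mathbb F_p$. At least half of all elements have this degree. Choose $\zeta\in\mathbb F_{p^t}$ uniformly and independently. This takes an expected $O(t\log p)=O(N^{1-\gamma})$ random bits. The affine space
$$V=\{f\in\mathbb F_p[x]:\deg f\le\mu,\ f(\xi)=\zeta\}$$
has exactly $p^{\mu+1-t}$ elements, and linear algebra gives a polynomial-time encoder for it.

For $f\ne f'$ of degree at most $\mu$, the difference has fewer than $p$ roots. Thus $\Pr[f,f'\in V]\le2p^{1-2t}$. By part 1, each codeword has at most $p^{4d+6}$ others within distance $\delta N$. So the expected fraction of words of the subcode that are not isolated is at most
$$2p^{1-t}\,p^{4d+6}=2p^{7-2d}\le4^{-d}.$$

With probability at least $1-2^{-d}$, this fraction is at most $2^{-d}$. For large $p$ we have $d\ge\sqrt N$. To test whether a word is isolated, list decode around it and check which members of the list lie in $V$. ∎

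## 7. Proof of Theorem 4

This proof is independent of Sections 3 and 4. It uses Thommesen's union bound with random column multipliers. For earlier use of such multipliers with algebraic-geometry codes, see [USK].

Let $z$ and $r$ be as in (7). Let $k_0$ be the least even integer for which $q=2^{k_0}$ satisfies $5q^{-(1-r)/2}\le\eta/2$. Then $q\le4(10/\eta)^{2/(1-r)}$. With $n_0$ as in the theorem and $\omega=2^{-rn_0}$, we have
$$n_0\ge k_0,\qquad \frac1{q\omega}\le q^{-(1-r)/2}. \tag{10}$$

**The inner code.** For a uniformly random linear injection $\phi:\mathbb F_q\to\mathbb F_2^{n_0}$,
$$\mathbb E\sum_{a\ne0}z^{\operatorname{wt}\phi(a)}\le(q-1)\omega.$$
If $2k_0\le n_0$, condition on the image having relative distance at least $h^{-1}(1-2k_0/n_0)$. By a union bound, this event has probability at least $1-1/q$. In either case, we can fix $\phi$ with $\sum_az^{\operatorname{wt}\phi(a)}\le1+q\omega$.

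Poisson summation gives
$$\sum_az^{\operatorname{dist}(\phi(a),y)}=q\omega\sum_{u\in\phi(\mathbb F_q)^\perp}(-1)^{u\cdot y}(1-2\delta)^{\operatorname{wt}u}.$$
The right side is largest at $y=0$. So for every $y$ and uniform $a\ne0$,
$$\mathbb E_a\,z^{\operatorname{dist}(\phi(a),y)}\le\omega',\qquad\text{where }\omega'=\min\Big\{1,\frac{1+q\omega}{q-1}\Big\}.$$

**The outer code.** Use the tower of Section 2 with $\sqrt q$ in place of $p$. It satisfies $g/n\le2q^{-1/2}$ [GS]. Let $\mathcal A$ be the outer code, of dimension $k$. Its distance is at least $n-k+1-g$. By the Singleton bound, at most $q^{k+g-j}$ of its nonzero words vanish on $j$ prescribed coordinates. Expanding the product therefore gives
$$\sum_{0\ne c\in\mathcal A}\ \prod_{i=1}^n\big(\omega'+(1-\omega')\mathbf 1[c_i=0]\big)\le q^{k+g}\Big(\omega'+\frac{1-\omega'}q\Big)^n\le q^{k+g}\Big(\omega+\frac2q\Big)^n.$$

Apply Markov's inequality to the distances from $0^N$ and from $1^N$. Let $R=kk_0/N$. By (7) and (10), the probability that some nonzero weight lies outside $(\delta N,(1-\delta)N)$ is at most
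$$\begin{aligned}
2z^{-\delta N}q^{k+g}\Big(\omega+\frac2q\Big)^n
&=2^{1-(1-h(\delta)-R)N}\,q^g\Big(1+\frac2{q\omega}\Big)^n\\
&\le2^{1-\eta N+5q^{-(1-r)/2}N}\le2^{1-\eta N/2}.
\end{aligned}$$
This proves the theorem. ∎

**Comparison with [MK].** Let $R\to0$, and take $\eta=R^2$ and $\delta=h^{-1}(1-R-R^2)$. Then $r=\Theta(\sqrt R)$ and $q=O(R^{-4})$. Both constituent rates are $\Theta(\sqrt R)$, and the inner relative distance is at least $1/2-O(R^{1/4})$.

The scalings have description length $O(\sqrt R\,N)$. The generalized minimum distance decoder of [MK, §5.3] applies unchanged and corrects a fraction $1/4-O(R^{1/4})$ of errors. So the alphabet size drops from exponential in $R^{-1/2}$ to polynomial, while their guarantees on distance, description length and decoding are retained. This answers the second open problem in [MK, §6.3].

## References

- [BCPZZ] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. Algorithmic list decoding of Reed–Solomon codes up to capacity. arXiv:2609.08005, 2026.
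- [DMW] D. Doron, J. Mosheiff, M. Wootters. When do low-rate concatenated codes approach the Gilbert–Varshamov bound? RANDOM 2024; arXiv:2405.08584.
- [GI] V. Guruswami, P. Indyk. Efficiently decodable codes meeting Gilbert–Varshamov bound for low rates. SODA 2004.
- [GR] V. Guruswami, A. Rudra. Better binary list decodable codes via multilevel concatenation. *IEEE Trans. Inform. Theory* 55, 2009.
- [GS] A. Garcia, H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. *J. Number Theory* 61, 1996.
- [GX] V. Guruswami, C. Xing. List decoding Reed–Solomon, algebraic-geometric, and Gabidulin subcodes up to the Singleton bound. STOC 2013.
- [HRW] B. Hemenway, N. Ron-Zewi, M. Wootters. Local list recovery of high-rate tensor codes and applications. FOCS 2017; arXiv:1706.03383.
- [J] F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed–Solomon codes. arXiv:2609.05870, 2026.
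- [K] S. Kopparty. List-decoding multiplicity codes. *Theory of Computing* 11, 2015.
- [KV] R. Koetter, A. Vardy. Algebraic soft-decision decoding of Reed–Solomon codes. *IEEE Trans. Inform. Theory* 49, 2003.
- [MK] Y. Maeda, R. Kondo. Concatenated codes with one inner code: low-rate Gilbert–Varshamov asymptotics from algebraic-geometric codes. arXiv:2611.16179, 2026.
- [R] A. Rudra. *List Decoding and Property Testing of Error-Correcting Codes.* PhD thesis, University of Washington, 2007.
- [SAKSD] K. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth, V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert–Varshamov bound. *IEEE Trans. Inform. Theory* 47, 2001.
- [Sh] V. Shoup. New algorithms for finding irreducible polynomials over finite fields. *Math. Comp.* 54, 1990.
- [St] H. Stichtenoth. *Algebraic Function Fields and Codes*, 2nd ed. Springer, 2009.
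- [T] C. Thommesen. The existence of binary linear concatenated codes with Reed–Solomon outer codes which asymptotically meet the Gilbert–Varshamov bound. *IEEE Trans. Inform. Theory* 29, 1983.
- [USK] T. Umeda, K. Sakakibara, M. Kasahara. Notes on the average binary weight enumerator of generalized algebraic-geometric codes. *IEICE Trans. Fundamentals* E79-A, 1996.
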